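\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{Analysis and optimization of a tempered Monte Carlo method for hypergraph unreliability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Reliable networks rarely fail, which makes their failure probability hard to estimate by simulation. We consider the probability that a hypergraph on $n$ vertices becomes disconnected when its hyperedges fail independently. Cen, Li and Panigrahi approximated this quantity in quasi-polynomial time and asked whether polynomial time is possible. We show that it is. We let the temperature of each hyperedge depend on the current state, correct by an explicit weight, and reduce the choice of temperatures to an optimization problem that does not involve the network. For hypergraphs the solution gives an unbiased estimator, computable in nearly linear time, whose relative second moment is at most $\binom n2$. When groups of up to $s$ hyperedges fail together, a geometric choice of temperatures gives running time $L^{O(\log(s+1))}$ on inputs of length $L$. This exponent is nearly optimal under the randomized exponential time hypothesis.
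\end{abstract}

\section{Introduction}

The \emph{unreliability} of a network is the probability that it becomes disconnected when its links fail independently. Computing it exactly is \#P-hard \cite{probal}, and it is often so small that direct simulation never observes a failure. For graphs the approximation problem is well understood. Karger \cite{kar99} gave the first fully polynomial randomized approximation scheme (FPRAS). A sequence of improvements, among them the unbiased estimator of \cite{kar16}, has led to almost linear running time \cite{clp25}.

Less is known when one failure can remove many connections at once. The basic model is a \emph{hypergraph}, in which a link joins any number of vertices. More generally, a \emph{hedge} is a group of links that fail together \cite{gkp}. The analysis for graphs rests on the fact that there are only polynomially many cuts of nearly minimal weight, and this is false for hypergraphs. Cen, Li and Panigrahi \cite{clp24} nevertheless obtained a scheme for $n$ vertices and $m$ hyperedges that takes time $m^{O(\log n)}$ for fixed accuracy. They also gave a second quasi-polynomial scheme that allows a small additive error, and they left open whether polynomial time can be achieved. To our knowledge these are the best results to date, and no scheme of comparable speed is known for hedges.

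Our approach has a parallel in the study of accelerated Monte Carlo. In \emph{infinite swapping} \cite{dlpd}, the temperature felt by each component of a system depends on the current state, and explicit weights undo the distortion. At low temperature the component with the highest energy is the hottest. Dupuis and Wu \cite{dupwu}, building on \cite{dws}, found that the weights account for most of the variance reduction. They turned the choice of temperatures into an explicit optimization problem. With geometric temperature ratios the intermediate terms in the second moment cancel for every energy landscape, and the remaining loss is proportional to the smallest ratio.

Our scheme for unreliability resembles this design. The components of the system are the hyperedges, and the one that would do the most to reconnect the network is made the hottest. The temperature ratios are chosen so that the weight telescopes. Our scheme performs no swaps and uses no theorem from \cite{dupwu}. The usual guarantees for tempering require mixing within a limited number of modes \cite{wsh,son}, and annealing reductions require a sampler at each temperature \cite{glyyz}. We need neither.

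The outcome is an FPRAS for hypergraph unreliability with arbitrary failure probabilities, which settles the question of \cite{clp24}. The same estimator handles fragmentation into $k$ pieces and, for a common failure probability, the whole lower tail of the edge connectivity. For graphs these two variants go back to \cite{kar99}. For hedges we obtain an FPRAS when the groups have bounded size, and a quasi-polynomial scheme in general.

Several ingredients are known. The continuous time contraction process is due to Lomonosov and Polesskii \cite{lompol}, and was used for simulation in \cite{egl}. The bound $n^2p^{\lambda}$ on the unreliability, for failure probability $p$ and minimum cut $\lambda$, comes from \cite{lompol} for graphs and from \cite{clp24} for hypergraphs. Discouraging the contraction of large hyperedges, and averaging over cuts that isolate $k-1$ vertices, are ideas from the minimum cut algorithm of Chandrasekaran, Xu and Yu \cite{cxy}; see also \cite{fpz}. Our tradeoff for hedges has a counterpart in the minimum cut algorithms of \cite{gkp}. Building a change of measure from a function that satisfies a one-sided inequality is the subsolution method of Dupuis and Wang \cite{dupwan}.

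Section \ref{sec:problem} sets up the problem, and Section \ref{sec:mc} defines the estimator and the measure of its performance. The main results are stated in Section \ref{sec:results}, along with a discussion of where the variance reduction comes from. They are proved in Section \ref{sec:proof}, apart from the cost of generating one sample. That cost is bounded in Section \ref{sec:cost}, which also contains examples. The Appendix deals with finite precision.

\section{Problem formulation}
\label{sec:problem}

Fix a set of $n\geq2$ vertices. A \emph{hedge} is a nonempty family of disjoint sets of vertices, called its \emph{parts}, each with at least two vertices. A \emph{network} is a finite collection $\cH$ of $m$ hedges, with repetitions allowed. Its \emph{span} $s$ is the largest number of parts in a hedge. When $s=1$ the network is a hypergraph, and its hedges are called hyperedges. We write $N$ for $n$ plus the total size of all parts of all hedges.

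For $S\subset\cH$, join two vertices if they lie in a common part of a hedge of $S$. Let $c(S)$ be the number of connected components of the resulting graph. Thus $c(\emptyset)=n$, and $c$ is nonincreasing in $S$.

Each hedge $e$ fails independently with probability
\[
p_e=\ee^{-Tw_e},\qquad w_e>0,
\]
where $T>0$ plays the role of an inverse temperature. Given $p_e\in(0,1)$, one can take $T=1$ and $w_e=\log(1/p_e)$. Hedges with $p_e=1$ or $p_e=0$ can be deleted or contracted beforehand. Let $S$ be the random set of surviving hedges. For $2\leq k\leq n$ we wish to estimate
\[
u_k\doteq\P\left(c(S)\geq k\right).
\]
The unreliability is $u\doteq u_2$. With $w(F)\doteq\sum_{e\in F}w_e$, define
\[
\lambda_k\doteq\min\left\{w(F):F\subset\cH,\ c(\cH\setminus F)\geq k\right\},\qquad\lambda\doteq\lambda_2 .
\]
The failure of a minimizing $F$ forces $c(S)\geq k$, and there are at most $2^m$ possible sets of failures. Hence
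\begin{equation}
\ee^{-T\lambda_k}\leq u_k\leq2^m\ee^{-T\lambda_k}. \label{eqn:rate}
\end{equation}
So $\lambda_k$ is the large deviation rate of $u_k$, but the prefactor is not under control.

In statements about running time the $p_e$ are given as fractions, and $L$ is the length of the input in bits. In particular $N\leq L$ and $\sum_e\log(1/p_e)\leq L$. An \emph{approximation scheme} takes the input and $\delta\in(0,1)$, and returns a number that has relative error at most $\delta$ with probability at least $2/3$. It is an FPRAS if its running time is polynomial in $L$ and $1/\delta$.

\section{Accelerated Monte Carlo}
\label{sec:mc}

\subsection{The contraction process}

Let $\{S_t\}_{t\geq0}$ be the Markov process on subsets of $\cH$ that starts at $\emptyset$ and adds each absent hedge $e$ at rate $w_e$. The hedges are added independently, and $e$ is still absent at time $T$ with probability $p_e$. Therefore $S_T$ has the law of the set of survivors, and running the process forward in time amounts to cooling the network. The straightforward estimator of $u_k$ is $1_{\{c(S_T)\geq k\}}$. It needs about $1/u_k$ samples.

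\subsection{Tempered contraction}

We give each hedge its own temperature, which changes as the process evolves.

\begin{definition}
A \textbf{profile of order} $k$ is a nondecreasing function $\Phi:\{1,\ldots,n\}\rightarrow[0,\infty)$ such that $\Phi(j)>0$ if and only if $j\geq k$. For $S$ with $c(S)\geq k$ and $e\notin S$, the associated \textbf{temperature ratio} is
\[
\alpha_e(S)\doteq\frac{\Phi\left(c(S\cup\{e\})\right)}{\Phi\left(c(S)\right)}\in[0,1].
\]
\end{definition}

The \emph{tempered process} $\{\bar S_t\}_{t\geq0}$ starts at $\emptyset$, and in state $S$ it adds $e\notin S$ at rate $\alpha_e(S)w_e$. In effect the inverse temperature of $e$ is multiplied by $\alpha_e(S)$. The more components a hedge would merge, the hotter it is. A hedge that would leave fewer than $k$ components has infinite temperature and is never added. Define
\[
\kappa(S)\doteq\sum_{e\notin S}\left(1-\alpha_e(S)\right)w_e .
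\]
Our estimator of $u_k$ is the weight
\begin{equation}
\theta\doteq\frac{\Phi(n)}{\Phi\left(c(\bar S_T)\right)}\exp\left(-\int_0^T\kappa(\bar S_t)\,dt\right). \label{eqn:theta}
\end{equation}
Generating $\theta$ requires no knowledge of $\lambda_k$ or of any cut.

\subsection{Performance measure}

\begin{definition}
The \textbf{relative second moment} of an unbiased estimator $Y$ of $v>0$ is $\E Y^2/v^2$.
\end{definition}

Suppose the relative second moment is at most $B$. By Chebyshev's inequality, the mean of $\lceil4B/\delta^2\rceil$ independent copies of $Y$ has relative error at most $\delta$ with probability at least $3/4$. We will always obtain $B$ from a pointwise bound:
\begin{equation}
0\leq Y\leq Bv\quad\text{implies}\quad\E Y^2\leq Bv\,\E Y=Bv^2. \label{eqn:pointwise}
\end{equation}

\begin{remark}
Call $\liminf_{T\rightarrow\infty}-T^{-1}\log\E\theta^2$ the \emph{decay rate} of the second moment. By \eqref{eqn:rate} and Jensen's inequality it is at most $2\lambda_k$ for an unbiased estimator. This is the analogue of the benchmark in \cite{dupwu}. An FPRAS needs more, since the prefactor must also be polynomial in the size of the network.
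\end{remark}

We count arithmetic operations on real numbers, evaluations of $\exp$ and $\log$, and draws of uniform variables at unit cost. The Appendix shows that the passage to bit operations costs only a polynomial factor.

\section{Statement of the Main Results}
\label{sec:results}

We begin with hypergraphs, where the benchmark is attained with a polynomial prefactor. We then turn to general hedges, where the gap to the benchmark decays geometrically in a design parameter.

\subsection{Hypergraph model}

Define
\[
\Phi_k(j)\doteq\binom{j}{k-1}\binom{j-1}{k-1},\qquad B_{n,k}\doteq\frac{\Phi_k(n)}{k}\leq n^{2k-2}.
\]
Then $\Phi_k$ is a profile of order $k$ with $\Phi_k(k)=k$. In particular $\Phi_2(j)=j(j-1)$ and $B_{n,2}=\binom n2$.

\begin{theorem}
\label{thm:hyper}
Let $\cH$ be a hypergraph with arbitrary failure probabilities, and let $\theta$ be given by \eqref{eqn:theta} with $\Phi=\Phi_k$. Then $\E\theta=u_k$, and
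\[
0\leq\theta\leq B_{n,k}\,\ee^{-T\lambda_k}\leq B_{n,k}\,u_k .
\]
For each fixed $k$ there is an FPRAS for $u_k$ that uses $O(n^{2k-2}\delta^{-2}N\log^2N)$ operations. In particular, hypergraph unreliability has an FPRAS that uses $O(n^2\delta^{-2}N\log^2N)$ operations.
\end{theorem}

Example \ref{ex:cycle} shows that the resulting bound $\binom n2$ on the relative second moment is sharp for this estimator. We do not match the almost linear time known for graphs.

The next result concerns networks that stay connected but become fragile. For an integer $h\geq0$, let $v_h$ be the probability that the surviving hypergraph can be disconnected by deleting at most $h$ further hyperedges. Thus $v_0=u$.

\begin{theorem}
\label{thm:tail}
Let $\cH$ be a hypergraph whose hyperedges have a common failure probability $p\in(0,1)$. For every $h$ there is an unbiased estimator $Y$ of $v_h$ such that
\[
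0\leq Y\leq(m+1)\binom n2v_h,
\]
and a sample of $Y$ can be generated in polynomial time. Hence there is an FPRAS for $v_h$, with $h$ part of the input.
\end{theorem}

\begin{remark}
The scheme also produces typical failures. Compute $\lambda$, and accept $\bar S_T$ with probability $\theta\,\ee^{T\lambda}/\binom n2$. By Lemma \ref{lem:weights} below, an accepted set has exactly the law of the survivors conditioned on disconnection. The expected number of trials is at most $\binom n2$.
\end{remark}

\subsection{Sources of variance reduction}

Heating the hyperedges keeps every sample inside the rare set. This alone says nothing about the variance, since the weight could fluctuate over many orders of magnitude. Two properties of \eqref{eqn:theta} prevent that.

First, the likelihood ratio contains a factor $1/\alpha_e$ for each jump, and any one of these can be polynomially large. Bounding them separately would compound the loss. Because the ratios are quotients of a single profile, their product collapses to $\Phi(n)/\Phi(c(\bar S_T))$.

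Second, the exponential smallness of $u_k$ is carried by the rate $\kappa$. Each current component defines a cut. For $k=2$, the profile is chosen so that $\kappa$ is at least the average weight of these cuts, and hence at least $\lambda$, along every path. The other cuts of the network never enter the analysis, so it does not matter how many there are.

\subsection{Hedge model}

A hedge can meet every component and still leave the network disconnected. Such a hedge cannot be given infinite temperature without introducing a bias. We give it a ratio of at most $2^{-K}$ instead. As in \cite{dupwu}, this ratio then bounds the gap to the benchmark.

\begin{theorem}
\label{thm:hedge}
Let $\cH$ have span $s$, and let $K\geq1$ be an integer. For each of the following profiles of order $2$ we have $\E\theta=u$.
\begin{enumerate}
\item[(i)] If $\Phi(j)=j^K$ for $j\geq2$, then
\[
0\leq\theta\leq(n/2)^K\,\ee^{-(1-2^{-K})T\lambda}.
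\]
In particular, the decay rate of the second moment is at least $(2-2^{-K})\lambda$.
\item[(ii)] Let $a\doteq1+\lceil\log_{4/3}(s+1)\rceil$. If $\Phi(j)=j^a(j\wedge2s)^K$ for $j\geq2$, then
\[
0\leq\theta\leq n^as^K\,\ee^{-(1-2^{-K})T\lambda}.
\]
\end{enumerate}
Taking $K=\lceil\log_2L\rceil$ in (ii) gives an approximation scheme for $u$ that uses $L^{O(\log(s+1))}\delta^{-2}$ operations. This is an FPRAS for each fixed span, and a quasi-polynomial scheme for all networks.
\end{theorem}

\begin{remark}
The exponent cannot be improved by much. Jaffke et al.\ \cite{jlmps} proved that, under the exponential time hypothesis, the least number $d$ of hedges whose removal disconnects a network cannot be computed in time $(nm)^{o(\log n/(\log\log n)^2)}$. Give every hedge failure probability $p=2^{-m-3}$, so that $L$ is polynomial in $n$ and $m$. Then \eqref{eqn:rate} reads $p^d\leq u\leq p^{d-1}/8$, and an estimate of $u$ within a factor of $2$ determines $d$. Since $s\leq n$, the randomized form of the hypothesis rules out replacing $O(\log(s+1))$ by $o(\log s/(\log\log s)^2)$.
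\end{remark}

\section{Proof of Theorems \ref{thm:hyper}, \ref{thm:tail} and \ref{thm:hedge}}
\label{sec:proof}

We first check that the weight removes the bias.

\begin{lemma}
\label{lem:weights}
For any profile of order $k$ and any function $g$ on subsets of $\cH$,
\[
\E\left[\theta\,g(\bar S_T)\right]=\E\left[g(S_T)1_{\{c(S_T)\geq k\}}\right].
\]
\end{lemma}

\begin{proof}
A path $\sigma$ on $[0,T]$ is specified by distinct hedges $e_1,\ldots,e_i$ and the times $0<t_1<\cdots<t_i<T$ at which they are added. Its density under the law of $\{S_t\}$ is
\[
\prod_{\ell=1}^iw_{e_\ell}\cdot\exp\Big(-\int_0^T\sum_{e\notin\sigma_t}w_e\,dt\Big).
\]
If $c(\sigma_T)<k$, then its density under the law of $\{\bar S_t\}$ is zero. Otherwise $c(\sigma_t)\geq k$ for all $t\leq T$, and that density is
\[
\prod_{\ell=1}^i\alpha_{e_\ell}(\sigma_{t_\ell-})\,w_{e_\ell}\cdot\exp\Big(-\int_0^T\sum_{e\notin\sigma_t}\alpha_e(\sigma_t)w_e\,dt\Big).
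\]
The product of the temperature ratios telescopes to $\Phi(c(\sigma_T))/\Phi(n)>0$. Hence the first density divided by the second is \eqref{eqn:theta} evaluated at $\sigma$. Multiply by $g(\sigma_T)$ and integrate.
\end{proof}

Taking $g=1$ gives $\E\theta=u_k$. Since $\Phi$ is nondecreasing, \eqref{eqn:theta} also gives
\begin{equation}
0\leq\theta\leq\frac{\Phi(n)}{\Phi(k)}\exp\Big(-T\min_{S:\,c(S)\geq k}\kappa(S)\Big). \label{eqn:bound}
\end{equation}
It remains to bound $\kappa$ from below.

Fix $S$. Say that a hedge \emph{touches} a component $D$ of $S$ if one of its parts meets both $D$ and the complement of $D$. Let $r_e=r_e(S)$ be the number of components touched by $e$, and call $e$ \emph{active} if $r_e>0$. Hedges in $S$ are inactive. An inactive hedge outside $S$ has $\alpha_e(S)=1$, so only active hedges contribute to $\kappa$. Define
\[
\cT_s\doteq\left\{(j,r,j-r+b)\in\mathbb{N}^3:2\leq r\leq j\leq n,\ 1\leq b\leq s\wedge(r/2)\right\}.
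\]

\begin{lemma}
\label{lem:geometry}
Let $j=c(S)\geq k$.
\begin{enumerate}
\item[(a)] If $e$ is active, then $(j,r_e,c(S\cup\{e\}))\in\cT_s$.
\item[(b)] We have
\[
\sum_{e\text{ active}}w_e\left[1-\binom{j-r_e}{k-1}\Big/\binom{j}{k-1}\right]\geq\lambda_k .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Form a graph on the components of $S$, with two components adjacent if some part of $e$ meets both. The touched components are the non-isolated vertices of this graph. They form some number $b\geq1$ of connected groups. Each group has at least two members, so $b\leq r_e/2$. Each part of $e$ contributes edges to at most one group, so $b\leq s$. Adding $e$ replaces the $r_e$ touched components by these $b$ groups.

(b) Take distinct components $D_1,\ldots,D_{k-1}$, and let $F$ be the set of hedges that touch at least one of them. Each $D_i$ is a union of components of $\cH\setminus F$. So is the complement of $\bigcup_iD_i$, which is nonempty because $j\geq k$. Therefore $c(\cH\setminus F)\geq k$ and $w(F)\geq\lambda_k$. Now choose the $k-1$ components uniformly at random. The expression in brackets is the probability that $e\in F$, and the claim follows by taking expectations.
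\end{proof}

\subsection{Bounds for the optimization problem}

For a profile of order $2$ define
\[
\gamma_s(\Phi)\doteq\min_{(j,r,j')\in\cT_s}\ \frac jr\left(1-\frac{\Phi(j')}{\Phi(j)}\right).
\]
The triple $(2,2,1)$ shows that $\gamma_s(\Phi)\leq1$. For $k=2$ the bracket in Lemma \ref{lem:geometry}(b) equals $r_e/j$. The two parts of that lemma therefore give
\[
\kappa(S)\geq\gamma_s(\Phi)\sum_ew_e\,r_e/j\geq\gamma_s(\Phi)\lambda ,
\]
and by \eqref{eqn:bound}
\begin{equation}
\theta\leq\frac{\Phi(n)}{\Phi(2)}\,\ee^{-\gamma_s(\Phi)T\lambda}. \label{eqn:design}
\end{equation}
The design problem is to make $\gamma_s(\Phi)$ large while keeping $\Phi(n)/\Phi(2)$ small. The network enters it only through $n$ and $s$. The next lemma solves the problem for hypergraphs and for unrestricted span, and gives a bound between these two extremes.

\begin{lemma}
\label{lem:opt}
Let $K\geq1$ be an integer.
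\begin{enumerate}
\item[(a)] We have $\gamma_1(\Phi_2)=1$. Any profile with $\gamma_1(\Phi)=1$ satisfies $\Phi(n)/\Phi(2)\geq\binom n2$.
\item[(b)] The profile in Theorem \ref{thm:hedge}(i) satisfies $\gamma_s(\Phi)\geq1-2^{-K}$ for every $s$. Conversely, suppose that $n=2^d\geq4$, $s\geq n/2$ and $\Phi(n)/\Phi(2)\leq(n/2)^K$. Then $\gamma_s(\Phi)\leq1-2^{-K}$, with equality only if $\Phi(2),\Phi(4),\ldots,\Phi(n)$ is geometric with ratio $2^K$.
\item[(c)] The profile in Theorem \ref{thm:hedge}(ii) satisfies $\gamma_s(\Phi)\geq1-2^{-K}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(j,r,j')\in\cT_s$ and put $x\doteq r/j\in(0,1]$. The definition of $\cT_s$ gives
\begin{equation}
j'/j\leq1-x/2\qquad\text{and}\qquad j'\leq j-r+s. \label{eqn:jprime}
\end{equation}

(a) Here $j'=j-r+1$. Since $r\geq2$,
\[
\frac{\Phi_2(j')}{\Phi_2(j)}=\frac{j-r+1}{j-1}\cdot\frac{j-r}{j}\leq1-x .
\]
Conversely, if $\gamma_1(\Phi)=1$, then the triples $(j,2,j-1)$ give $\Phi(j)\geq\frac{j}{j-2}\Phi(j-1)$ for $j\geq3$. The product of these factors is $\binom n2$.

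(b) The function $x\mapsto(1-x/2)^K$ is convex on $[0,1]$, so it lies below its chord. By \eqref{eqn:jprime},
\[
\Phi(j')/\Phi(j)\leq(1-x/2)^K\leq1-(1-2^{-K})x .
\]
For the converse, the triples $(2^i,2^i,2^{i-1})$ give
\[
\gamma_s(\Phi)\leq1-\Phi(2^{i-1})/\Phi(2^i),\qquad i=2,\ldots,d .
\]
The product of these $d-1$ quotients is $\Phi(2)/\Phi(n)\geq2^{-K(d-1)}$. Hence the largest of them is at least $2^{-K}$, with equality only if all of them equal $2^{-K}$.

(c) Suppose first that $r=j$. Then $j'\leq s\wedge(j/2)=\frac12(j\wedge2s)$, and so $\Phi(j')/\Phi(j)\leq2^{-K}$, as required.

Now suppose that $r<j$. Since $\Phi(j')/\Phi(j)\leq(j'/j)^a$, it suffices to show that $(j'/j)^a\leq1-x$. Note that $a\geq3$. If $x\leq1/2$, then
\[
(j'/j)^a\leq(1-x/2)^3\leq1-x .
\]
The last inequality holds at $x=0$ and $x=1/2$, and hence in between by convexity. If $x>1/2$, then \eqref{eqn:jprime} gives $j'/j\leq3/4$. Because $j-r\geq1$, it also gives $j'\leq(s+1)(j-r)$. Therefore
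\[
(j'/j)^a\leq(3/4)^{a-1}(s+1)(1-x)\leq1-x
\]
by the choice of $a$.
\end{proof}

\subsection{Completion of the proofs}

The bounds on the cost of one sample that are used here are proved in Lemma \ref{lem:cost}.

\begin{proof}[Proof of Theorem \ref{thm:hyper}]
Let $j=c(S)\geq k$, and let $e$ be active. Since $s=1$, Lemma \ref{lem:geometry}(a) gives $r_e\geq2$ and $c(S\cup\{e\})=j-r_e+1$. Thus
\[
\alpha_e(S)=\frac{\binom{j-r_e+1}{k-1}}{\binom{j-1}{k-1}}\cdot\frac{\binom{j-r_e}{k-1}}{\binom{j}{k-1}}\leq\frac{\binom{j-r_e}{k-1}}{\binom{j}{k-1}} .
\]
By Lemma \ref{lem:geometry}(b), $\kappa(S)\geq\lambda_k$. The bounds on $\theta$ now follow from \eqref{eqn:bound} and \eqref{eqn:rate}. By \eqref{eqn:pointwise} it suffices to average $\lceil4B_{n,k}/\delta^2\rceil$ samples, and each costs $O(N\log^2N)$ operations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hedge}]
The bounds in (i) and (ii) follow from \eqref{eqn:design} and Lemma \ref{lem:opt}. For (ii) we use
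\[
\frac{\Phi(n)}{\Phi(2)}=\left(\frac n2\right)^a\left(\frac{n\wedge2s}{2}\right)^K\leq n^as^K .
\]
The decay rate in (i) follows from $\E\theta^2\leq u\max\theta$ and the upper bound in \eqref{eqn:rate}.

Now let $K=\lceil\log_2L\rceil$. Then $2^{-K}T\lambda\leq L^{-1}\sum_e\log(1/p_e)\leq1$ and $s^K\leq(2L)^{\log_2s}$. By (ii) and the lower bound in \eqref{eqn:rate},
\[
\theta\leq3\,n^a(2L)^{\log_2s}\,u .
\]
Since $a=O(\log(s+1))$ and one sample costs $O(nN)$ operations, \eqref{eqn:pointwise} gives the stated running time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
We simulate disconnection at a second, higher temperature and then repair some of the failures. To avoid overcounting we single out one cut, in the manner of \cite{klm}.

For $S\subset\cH$, let $C(S)$ be a smallest subset of $S$ with $c(S\setminus C(S))\geq2$, chosen by a fixed deterministic algorithm. This takes polynomial time. Indeed, the cut function of a hypergraph is symmetric and submodular, and such a function can be minimized over nonempty proper subsets in polynomial time \cite{que}.

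Put $d\doteq|C(\cH)|$ and $q\doteq1-p$. If $h\geq d$, then $v_h=1$. If $h=0$, then Theorem \ref{thm:hyper} applies. So assume $1\leq h<d$. The number $X$ of survivors in $C(\cH)$ is binomial with parameters $d$ and $q$, and $v_h\geq\P(X\leq h)$. We use the fact that a binomial law with parameters $d$ and $y\in(0,1)$ has a mode at $\lfloor(d+1)y\rfloor$, which has probability at least $1/(d+1)$.

If $h\geq dq$, then $\lfloor(d+1)q\rfloor\leq h$ and so $v_h\geq1/(d+1)$. In this case let $Y$ be the indicator of $|C(S)|\leq h$, with $S$ a direct sample of the survivors.

If $h<dq$, define
\[
p'\doteq\frac{pd}{d-h}\in(p,1),\qquad\tau\doteq\frac{hp}{(d-h)q}\in(0,1).
\]
Then $q\tau=p'h/d$ and $p=p'(1-h/d)$. It follows that
\begin{equation}
v_h\geq\P(X=h)=\tau^{-h}(p')^d\binom dh\Big(\frac hd\Big)^h\Big(1-\frac hd\Big)^{d-h}\geq\frac{\tau^{-h}(p')^d}{d+1}. \label{eqn:lower}
\end{equation}
Given a set $S'$, form $S\supset S'$ by adding each hyperedge outside $S'$ independently with probability $h/d$, and put
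\[
G\doteq\tau^{-|C(S)|}\,1_{\{|C(S)|\leq h,\ C(S)\cap S'=\emptyset\}} .
\]
Suppose for the moment that $S'$ is the set of survivors for failure probability $p'$. Each hyperedge then lies outside $S$ with probability $p$ and in $S\setminus S'$ with probability $q\tau$, independently of the others. So $S$ is the set of survivors for $p$. Given $S$, each of its members lies outside $S'$ independently with probability $\tau$. Hence $\E G=\P(|C(S)|\leq h)=v_h$. Moreover, $G\neq0$ forces $S'\subset S\setminus C(S)$, and so $c(S')\geq2$.

Now take instead $S'=\bar S_T$ from the tempered process with failure probability $p'$ and profile $\Phi_2$, and let $Y\doteq\theta G$. Lemma \ref{lem:weights}, with $g$ the conditional mean of $G$ given $S'$, shows that $\E Y=v_h$. By Theorem \ref{thm:hyper} and \eqref{eqn:lower},
\[
Y\leq\binom n2(p')^d\,\tau^{-h}\leq(m+1)\binom n2v_h .
\]
The FPRAS follows from \eqref{eqn:pointwise}.
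\end{proof}

\section{Bounds on the cost of one sample}
\label{sec:cost}

\begin{lemma}
\label{lem:cost}
Given a table of $\Phi$, a sample of $(\theta,\bar S_T)$ can be generated with $O(nN)$ operations. For a hypergraph with $\Phi=\Phi_k$ and $k$ fixed, $O(N\log^2N)$ operations suffice.
\end{lemma}

\begin{proof}
An inactive hedge stays inactive, and adding it changes neither the components nor $\kappa$. It is therefore enough to simulate the additions of active hedges, of which there are fewer than $n$. In state $S$ the waiting time is exponential with rate
\[
A(S)\doteq\sum_{e\text{ active}}\alpha_e(S)w_e ,
\]
and $e$ is selected with probability $\alpha_e(S)w_e/A(S)$. We stop at time $T$. To complete $\bar S_T$, each hedge that became inactive at a time $t\leq T$ without being selected is included independently with probability $1-\ee^{-w_e(T-t)}$.

In general, the number $c(S\cup\{e\})$ can be found from the component labels by a graph search, in time linear in the size of $e$. So each jump costs $O(N)$ operations, which proves the first claim.

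For a hypergraph, $\alpha_e(S)=\Phi_k(j-r_e+1)/\Phi_k(j)$ with $j=c(S)$. On the range $2\leq r_e\leq j$ this is a polynomial in $r_e$ of degree $2k-2$, whose coefficients depend only on $j$ and $k$. Place the hyperedges at the leaves of a balanced binary tree. At each node store the sums of $w_er_e^i$, for $0\leq i\leq2k-2$, over the active hyperedges below it. Then $A(S)$ and $\kappa(S)$ can be read from the root. Selecting a hyperedge, or changing one value $r_e$, takes $O(\log N)$ operations.

To maintain the $r_e$, store for each component a list of its vertices and a balanced search tree of the hyperedges that meet it. Define the mass of a component as the number of its vertices plus the sum of their degrees, so that the total mass is $N$. Carry out each jump as a sequence of pairwise mergers. In a merger, relabel the vertices of the lighter component and insert its hyperedges into the search tree of the heavier one. A hyperedge that is already present now meets one component fewer, and we update its entry. The cost is $O(\log N)$ per unit of mass of the lighter component. The mass of the component containing a given unit at least doubles each time that unit is charged, so it is charged at most $\log_2N$ times. This proves the second claim.
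\end{proof}

\subsection{Examples}

\begin{example}
Take one hyperedge of weight $1$ that contains every vertex, together with a complete graph whose edges have weight $1/(nT)$. There are $2^{n-1}-1$ distinct minimal cuts, with weights between $1$ and $1+n/(4T)$. For large $T$ they are all nearly minimum. Their failure probabilities sum to at least $(2^{n-1}-1)\ee^{-n/4}\ee^{-T}$, which is exponentially larger than $u\leq\ee^{-T}$. Thus neither listing the small cuts nor summing over them is effective. In the tempered process the large hyperedge has $\alpha_e=0$, and it contributes the exact factor $\ee^{-T}$ to $\theta$.
\end{example}

\begin{example}
\label{ex:cycle}
Let $\cH$ be a cycle with $n\geq3$, and take $\Phi=\Phi_2$. When there are $j$ components, all $j$ remaining edges have $\alpha_e=(j-2)/j$. With unit weights we get $\kappa\equiv2=\lambda$. Hence $\theta=\binom n2\ee^{-T\lambda}$ with probability tending to one as $T\rightarrow\infty$.

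Now lower the weight of two edges to $1-\omega$, with $\omega\in(0,1)$, and let $B$ be the event that neither is in $\bar S_T$. Lemma \ref{lem:weights} gives $\E[\theta1_B]=\ee^{-T\lambda}$. By the Cauchy--Schwarz inequality, $\E\theta^2\geq\ee^{-2T\lambda}/\P(B)$. As $T\rightarrow\infty$ we have $u\,\ee^{T\lambda}\rightarrow1$, and $\P(B)$ tends to the probability that these two edges are the ones left at the end. As $\omega\rightarrow0$ that probability tends to $\binom n2^{-1}$. So the relative second moment comes arbitrarily close to $\binom n2$.
\end{example}

\begin{example}
Let the vertex set be $\mathbb{F}_2^d$. For each $e$ fix a nonzero vector $g_e$, and let the parts of $e$ be the pairs $\{x,x+g_e\}$. The components of $S$ are the cosets of the subspace generated by $\{g_e:e\in S\}$. Every active hedge touches all of them and halves their number. With the profile of Theorem \ref{thm:hedge}(i), the number of components descends through $n,n/2,n/4,\ldots$, and every active hedge has ratio $2^{-K}$ until two components remain. These are the transitions that force the geometric choice in Lemma \ref{lem:opt}(b).
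\end{example}

\section{Appendix}

We show that the schemes can be run with finite precision. Take $T=1$. Since the $p_e\in(0,1)$ are fractions with at most $L$ bits, $2^{-L}\leq w_e\leq L$. The profiles used by the schemes are integer valued, and $\log\Phi(n)$ is polynomial in $L$. So the ratios $\alpha_e(S)$ can be computed exactly. In particular, one can decide whether $A(S)=0$. If it is not, then
\[
2^{-L}/\Phi(n)\leq A(S)\leq mL .
\]

A sample of $\theta$ is generated in at most $n$ stages, each of which uses two independent uniform variables $\xi$ and $\xi'$. The waiting time is $-\log\xi/A(S)$, and the next hedge is found by comparing $\xi'$ with at most $m$ cumulative probabilities. Given $\zeta>0$, call a stage \emph{ambiguous} if one of the following occurs:
\begin{itemize}
\item $\xi<\zeta$;
\item the time of the jump is within $\zeta$ of $1$;
\item $\xi'$ is within $\zeta$ of one of the cumulative probabilities.
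\end{itemize}
The waiting time has conditional density at most $mL$. A stage is therefore ambiguous with probability at most $(1+2mL+2m)\zeta\leq5mL\zeta$. If the scheme uses $M$ samples and $\zeta\doteq(500MnmL)^{-1}$, then with probability at least $0.99$ no stage is ambiguous.

On this event, computing the jump times and cumulative probabilities with error below $\zeta/2$ reproduces every decision of the exact algorithm. Apart from $\log\Phi(n)-\log\Phi(c(\bar S_1))$, the quantity $\log\theta$ is a sum of at most $n$ products of a rate and a time interval, and we compute it with error at most $\delta/10$. By the bounds above, both tasks need a number of random bits and bit operations per sample that is polynomial in $L$, $\log M$ and $\log(1/\delta)$.

Choose $M$ so that the exact algorithm has relative error at most $\delta/2$ with probability at least $3/4$. The computed average is within a factor $\ee^{\pm\delta/10}$ of the exact one. It therefore has relative error at most $\delta$ with probability at least $0.74$.

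In Theorem \ref{thm:tail}, the numbers $p'$ and $\tau$ are fractions of polynomial length, so the same argument applies to $\theta$. The at most $2m$ additional Bernoulli variables in each sample are generated by comparing a uniform variable with a threshold. Decreasing $\zeta$ by a polynomial factor makes these comparisons unambiguous as well.

\end{document}
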